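\documentclass[12pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\miss}{\operatorname{miss}}
\newcommand{\Test}{\textup{\textsc{Test}}}

\title{Convex hulls in unbounded dimension in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider three problems on polytopes in $\Rd$, where $d$ is part of the input and arbitrary degeneracies are allowed:
\begin{itemize}
\item[i)] Given $n$ linear inequalities and $m$ points, decide whether they describe the same polytope.
\item[ii)] Given $n$ points, list the $m$ facets of their convex hull; dually, list the $m$ vertices of a polytope given by $n$ inequalities.
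\item[iii)] Given a linear optimization oracle for a polytope, list its vertices and facets, $N$ in total.
\end{itemize}
We solve (i) and (ii) deterministically in time $n^{O(\sqrt{d\log m})}$, and (iii) in time $N^{O(\sqrt{d\log N})}$, up to factors polynomial in the bit length. In particular, the convex hull can be computed in time $n^{o(d)}$ whenever it has $2^{o(d)}$ facets. For input and output of size polynomial in $d$, the running time is $2^{O(\sqrt d\,\log^{3/2}d)}$. To our knowledge, all earlier bounds for this case were exponential in~$d$.
\end{abstract}

\section{Introduction}

Many problems on $n$ objects in $\Rd$ can be solved by exhaustive search in time $n^{O(d)}$, and it is a basic question whether the exponent has to be linear in $d$. Giannopoulos, Knauer and Rote~\cite{GKR09} examined this for enclosing cylinders, separation by two hyperplanes, and feasible subsystems. They proved these problems W[1]-hard in $d$, and showed that an exponent $o(d)$ for any of them would give an exponent $o(k)$ for $k$-clique.

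Here we take up the same question for the convex hull. The hull of $n$ points can have $n^{\Theta(d)}$ facets, so the question has to be asked in terms of the number $m$ of facets that are actually present. For points in general position the hull can be computed in time polynomial in the input and the output. Whether this is possible for all inputs is a long-standing open problem~\cite{ABS97,KP03}. The obstacle is that a polytope with few vertices and few facets can have exponentially many faces of intermediate dimension. Even for $n,m\le d^{O(1)}$, we know of no earlier algorithm with a $2^{o(d)}$ time bound, and none that merely checks a given list of facets for completeness within that time.

\paragraph{Results.}
We give deterministic algorithms for the following problems. Factors polynomial in the bit length of the input are omitted here.
\begin{itemize}
\item[i)] \emph{Polytope verification.} Whether $n$ inequalities and $m$ points in $\Rd$ describe the same polytope can be decided in time $n^{O(\sqrt{d\log m})}$ (Theorem~\ref{thm:verify}).
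\item[ii)] \emph{Vertex enumeration and convex hulls.} The $m$ vertices of a polytope given by $n$ inequalities can be listed in time $n^{O(\sqrt{d\log m})}$, and so can the $m$ facets of the hull of $n$ points. The number $m$ need not be known, and the bound holds for every prefix of the output (Theorems~\ref{thm:vertices} and~\ref{thm:hull}).
\item[iii)] \emph{Polytopes given implicitly.} If linear functions can be optimized over a polytope in polynomial time, then its $N$ vertices and facets can be listed in time $N^{O(\sqrt{d\log N})}$ (Theorem~\ref{thm:oracle}). This covers projections and Minkowski sums.
\end{itemize}
Thus the exponent of $n$ is sublinear in $d$ as soon as the output is subexponential in $d$. In terms of the total size $s$ of input and output, the three problems are solved in time $2^{O(\sqrt s\,\log^{3/2}s)}$. The bounds are unconditional. They do not settle whether polynomial time is possible, and they give no improvement when $d$ is a constant.

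\paragraph{Related work.}
In fixed dimension, Chazelle~\cite{Cha93} computes the hull in worst-case optimal time $O(n\log n+n^{\lfloor d/2\rfloor})$. Gift wrapping~\cite{CK70,Swa85}, shelling~\cite{Sei86} and backtracking~\cite{FLM97} have bounds in terms of the number of faces of all dimensions. Vertex enumeration takes time polynomial in input and output for simple polytopes (see Avis and Fukuda~\cite{AF92}), for simplicial polytopes (Bremner et al.~\cite{BFM98}), and for $0/1$-polytopes (Bussieck and L\"ubbecke~\cite{BL98}). Avis et al.~\cite{ABS97} gave families on which the main types of hull algorithms need superpolynomial time. Bremner~\cite{Bre99} extended this to incremental algorithms with an arbitrary insertion order.

It is well known that enumeration and verification are polynomially equivalent; see~\cite{ABS97,KP03}. Joswig and Ziegler~\cite{JZ04} reduced verification to a homology computation in a complex that may have exponential size. Two closely related problems are hard. It is coNP-complete to decide whether a polytope given by inequalities is contained in the hull of given points (Freund and Orlin~\cite{FO85}). It is also coNP-complete to decide whether a list of vertices of an \emph{unbounded} polyhedron is complete, if the extreme rays are not listed (Khachiyan et al.~\cite{KBBEG08}).

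\section{Preliminaries}

\subsection{Methodology}
All three results rest on one routine. It receives a polytope $P$, given by inequalities, and a set $V$ of known vertices. It either finds a further vertex or proves that there is none.

The routine looks for a face of $P$ that is not affinely spanned by its known vertices. Such a face yields a new vertex by linear programming, but it may lie deep in the face lattice. For example, let $P$ be the product of two simplices of dimension $d/2$, and let $V$ contain all vertices but one. Each face is a product of two simplices. If both have positive dimension, every vertex of the face is a corner of a parallelogram, so the known vertices span the face. Hence the faces that we look for have codimension at least $d/2$.

Our main observation is that a facet whose vertices are all known exposes a missing vertex at small codimension, provided that the facet contains most of a certain set $B$ of at most $d$ known vertices. We do not know $B$. We therefore collect $k$ such facets, chosen so that each known vertex lies on all but $O(\log m)$ of them. Whatever $B$ is, one of these facets contains all but $O((d\log m)/k)$ of its points. The facets themselves are verified recursively, and the recursion has only $n^{O(k)}$ calls because a verified facet remains useful inside every face that is visited later. Taking $k\approx\sqrt{d\log m}$ balances the two costs.

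Three ingredients are borrowed. Recursion on facets is the basis of gift wrapping~\cite{CK70,Swa85}. We choose the facets by doubling weights, as in Clarkson's algorithm for linear programming~\cite{Cla95} and Welzl's construction of spanning trees with low crossing number~\cite{Wel88}. Branching widely only when every branch shrinks the instance follows the dualization algorithm of Fredman and Khachiyan~\cite{FK96}.

\paragraph{Model of computation.}
We use the Turing machine model with rational input, and $L$ denotes the bit length of the input. The following tasks for a polytope given by inequalities take polynomial time by linear programming~\cite{GLS88}: testing emptiness, computing the affine hull, and finding a vertex that maximizes a linear function. Every vertex has bit length $L^{O(1)}$.

\subsection{Notation}
We write $[n]$ for $\{1,\dots,n\}$ and $\log$ for the binary logarithm. In time bounds, $\log m$ is read as $1$ if $m<2$.

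Throughout Section~\ref{sec:verify},
$$P=\{\,x\in\Rd\mid a_i\cdot x\le b_i \text{ for all } i\in[n]\,\}$$
is nonempty and bounded, with $d\ge1$; in particular $n>d$. Let $H_i=\{x\mid a_i\cdot x=b_i\}$, and let $H_I=\bigcap_{i\in I}H_i$ for $I\subseteq[n]$. A face $P\cap H_I$ is stored as the index set $I$. A polytope and the empty set count among the faces of that polytope.

For a face $F$ of $P$, each set $F\cap H_i$ is a face of $F$, and every facet of $F$ has this form if $\dim F\geq1$. The \emph{codimension in $F$} of a nonempty face $G$ of $F$ is $\dim F-\dim G$. If it equals $c$, then $G=F\cap H_I$ for some $I$ with $|I|\le c$, as one sees by descending through a chain of facets.

\section{Polytope verification (or finding a missing vertex)}
\label{sec:verify}

Let $V$ be a set of $m$ vertices of $P$. We compare each face with the part of $V$ that it contains.

\begin{definition}
A face $F$ of $P$ is \emph{complete} if all its vertices belong to $V$, that is, if $F=\conv(V\cap F)$. It is \emph{deficient} if $\aff(V\cap F)\ne\aff F$. The empty face is complete and not deficient.
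\end{definition}

Every face of a complete face is complete. A face of positive dimension is complete if all its facets are. A face of dimension $0$ is either complete or deficient.

\begin{lemma}\label{lem:extract}
In time polynomial in $L$ and $m$, one can test whether a face $F$ is deficient and, if it is, find a vertex of $P$ outside $V$.
\end{lemma}
\begin{proof}
We compute the two affine hulls and compare them. Suppose that $F$ is deficient. If $V\cap F=\emptyset$, any vertex of $F$ will do. Otherwise we compute an affine function that vanishes on $V\cap F$ but not on all of $F$, and we find vertices of $F$ that maximize and minimize it. The function is nonzero at one of them, and this vertex is not in $V$.
\end{proof}

\subsection{Complete faces expose missing vertices}

The next lemma is the only place where geometry is used. Note that the set $B$ does not depend on the face $E$.

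\begin{lemma}\label{lem:key}
Let $F$ be a face of $P$ that is neither complete nor deficient. Then there is a set $B\subseteq V\cap F$ with $|B|=\dim F$ and the following property. For every complete face $E$ of $F$, some face of $F$ of codimension at most $|B\setminus E|$ in $F$ is deficient.
\end{lemma}
\begin{proof}
Let $f=\dim F$; then $f\ge1$. The polytope $Q=\conv(V\cap F)$ has dimension $f$ and is a proper subset of $F$. So some facet inequality of $Q$ is violated on $F$. That is, there is an affine function $\ell$ on $\aff F$ that is nonnegative on $Q$, vanishes on a facet of $Q$, and is negative somewhere on $F$. Let $B$ consist of $f$ affinely independent vertices of this facet of $Q$.

Let $E$ be a complete face of $F$, and put $c=|B\setminus E|$. If $c=f$, we take a vertex of $F$ outside $V$, which is a deficient face of codimension $f$. Assume from now on that $c<f$.

Since $E$ is complete, we have $E\subseteq Q$, and so $\ell\ge0$ on $E$. Therefore
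$$G=\{\,x\in E\mid \ell(x)=0\,\}$$
is a face of $E$, and hence of $F$. It contains $B\cap E$, so
$$\dim G\ge f-c-1\ge0 .$$

We claim that $\ell$ takes a negative value on some face $G'$ of $F$ with $G\subset G'$ and $\dim G'=\dim G+1$. Move the origin to a relative interior point of $G$. Then $\ell$ is linear. Let $K$ be the cone generated by $F$. Its lineality space is $\aff G$, on which $\ell$ vanishes. The quotient $K/\aff G$ is a pointed polyhedral cone, whose extreme rays are generated by the faces $G'\supset G$ of $F$ of dimension $\dim G+1$. The function $\ell$ is negative somewhere on this cone, so it is negative on an extreme ray. This proves the claim.

The face $G$ is a facet of $G'$. The function $\ell$ vanishes on $G$ and is negative somewhere on $G'$, so it is negative on all of $G'\setminus G$. But $\ell\ge0$ on $V\cap F$. Hence $V\cap G'\subseteq G$, and $G'$ is deficient. Its codimension in $F$ is $f-\dim G-1\le c$.
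\end{proof}

We remove the dependence on $B$ by averaging. For a list $S=(i_1,\dots,i_j)$ of indices from $[n]$, with repetitions allowed, and for $v\in V$, let
$$\miss_S(v)=|\{\,t\in[j]\mid v\notin H_{i_t}\,\}| .$$

\begin{lemma}\label{lem:certificate}
Let $F$ be a face of $P$, let $S$ be a list of $k\geq1$ indices, and let $\mu\ge0$. Suppose that
\begin{itemize}\addtolength{\itemsep}{-0.4\baselineskip}
\item[\rm(a)] $F\cap H_i$ is complete for every $i$ in $S$,
\item[\rm(b)] $\miss_S(v)\le\mu$ for every $v\in V\cap F$, and
\item[\rm(c)] no face of $F$ of codimension at most $d\mu/k$ in $F$ is deficient.
\end{itemize}
Then $F$ is complete.
\end{lemma}
\begin{proof}
By (c), $F$ itself is not deficient. Suppose that it is not complete, and take $B$ from Lemma~\ref{lem:key}. Writing $S=(i_1,\dots,i_k)$, we get from (b) that
$$\sum_{t=1}^k|B\setminus H_{i_t}|=\sum_{v\in B}\miss_S(v)\le d\mu .$$
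So $|B\setminus H_i|\le d\mu/k$ for some $i$ in $S$. By (a), Lemma~\ref{lem:key} applies to $E=F\cap H_i$, and it gives a face that contradicts (c).
\end{proof}

\subsection{Collecting complete faces}

We fix the following parameters for the whole recursion:
$$\lambda=\lceil\log\max\{m,2\}\rceil,\qquad k=\bigl\lceil\sqrt{d\lambda}\,\bigr\rceil,\qquad \delta=\lambda/k .$$
A list $S$ defines a weight for every set $U\subseteq V$, namely
$$w_S(U)=\sum_{v\in U}2^{\miss_S(v)} .$$
An index $i$ is \emph{light} for a pair $(F,S)$ if $F\cap H_i$ is a facet of $F$ and
$$w_S\bigl((V\cap F)\setminus H_i\bigr)\le\delta\cdot w_S(V\cap F).$$
We write $S+i$ for the list $S$ with $i$ appended.

\paragraph{Algorithm.}
We call the following procedure with $F=P$ and the empty list $S$. As soon as a deficient face is \emph{reported}, the whole computation stops.

\medskip\noindent
$\Test(F,S)$:
\begin{enumerate}\addtolength{\itemsep}{-0.3\baselineskip}
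\item If $F$ is deficient, report it. Otherwise, if $\dim F=0$, return.
\item If $S$ has length $k$, examine $F\cap H_I$ for all $I\subseteq[n]$ with $|I|\le3k$. If one of these faces is deficient, report it; otherwise return.
\item If some index is light for $(F,S)$, let $i$ be the smallest one. Call $\Test(F\cap H_i,S)$, then call $\Test(F,S+i)$, and return.
\item Otherwise call $\Test(F\cap H_i,S)$ for every $i$ such that $F\cap H_i$ is a facet of $F$, and return.
\end{enumerate}

Each recursive call lowers the dimension of $F$ or lengthens $S$, so the recursion has depth at most $d+k$. We label the two calls in Step~3 by $\mathsf D$ (descend) and $\mathsf A$ (append), and a call in Step~4 by its index $i$. The \emph{address} of a call is the sequence of labels leading to it from the initial call. Different calls have different addresses. An address contains the label $\mathsf A$ at most $k$ times.

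\begin{lemma}\label{lem:weights}
Consider a call $\Test(F,S)$ in which $F$ is not deficient.
\begin{itemize}\addtolength{\itemsep}{-0.4\baselineskip}
\item[\rm(a)] Its address contains at most $2k$ labels from $[n]$.
\item[\rm(b)] Every $v\in V\cap F$ has $\miss_S(v)\le3\lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
We follow the quantity $W=w_S(V\cap F)$ along the address. Initially $W=m\le2^\lambda$. A call labeled $\mathsf D$ only removes vertices, so it does not increase $W$. A call labeled $\mathsf A$ doubles the weights of the vertices outside $H_i$. Since $i$ is light, this multiplies $W$ by at most $1+\delta\le e^{\delta}$. A call in Step~4 removes the vertices outside $H_i$. Since $i$ is not light, this multiplies $W$ by less than $1-\delta\le e^{-\delta}$.

Let $g$ be the number of labels from $[n]$ in the address. Then
$$W\le2^\lambda e^{\delta k}e^{-\delta g}=(2e)^{\lambda}e^{-\delta g}.$$
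The face $F$ is nonempty and not deficient, so $V\cap F\neq\emptyset$ and $W\ge1$. Hence $\delta g\le\lambda\ln(2e)\le2\lambda$, which is (a). For (b), we have $2^{\miss_S(v)}\le W\le(2e)^\lambda\le2^{3\lambda}$.
\end{proof}

\begin{lemma}\label{lem:correct}
Consider a call $\Test(F,S)$ of the recursion in which $F\cap H_j$ is complete for every $j$ in $S$. If this call returns, then $F$ is complete.
\end{lemma}
\begin{proof}
We use induction on $\dim F+k-|S|$, and distinguish the step in which the call returns. In every case $F$ is not deficient.

In Step~1, $F$ has dimension $0$ and is therefore complete.

In Step~2, we apply Lemma~\ref{lem:certificate} with $\mu=3\lambda$. Condition~(a) is our hypothesis, and condition~(b) is Lemma~\ref{lem:weights}(b). Since $3d\lambda/k\le3k$, Step~2 has checked condition~(c).

In Step~3, the first recursive call satisfies the hypothesis, because each $F\cap H_i\cap H_j$ with $j$ in $S$ is a face of the complete face $F\cap H_j$. This call has returned, so $F\cap H_i$ is complete by induction. Consequently the second call satisfies the hypothesis as well. It has also returned, so $F$ is complete by induction.

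In Step~4, all recursive calls satisfy the hypothesis for the same reason. By induction all facets of $F$ are complete, and so is $F$.
\end{proof}

\begin{lemma}\label{lem:time}
The algorithm takes time $n^{O(k)}L^{O(1)}$ and space polynomial in $L$ and $m$.
\end{lemma}
\begin{proof}
A vertex of $P$ is determined by $d$ of the hyperplanes, so $m\le\binom nd\le\min\{2^n,n^d\}$. The first bound gives $\lambda\le n$ and thus $k\le n$. Every address therefore has length at most $2n$.

At most one call has a deficient face $F$, since such a call ends the computation. By Lemma~\ref{lem:weights}(a), the address of any other call has at most $3k$ labels different from $\mathsf D$. It is determined by its length and by the positions and values of these labels. There are at most $2n$ positions and $n+1\le 2n$ values. Hence the number of calls is at most
$$1+(2n+1)(4n^2+1)^{3k}=n^{O(k)} .$$

Apart from its recursive calls, each call makes at most $1+(n+1)^{3k}$ deficiency tests, computes the dimensions of $n$ faces, and adds and compares weights of $O(n)$ bits. All faces are described by the original coefficients, so each of these operations takes time polynomial in $L$ and $m$. Finally, $m\le n^d$ gives $\lambda\le2d\log n$. So $\lambda\le\sqrt{2d\lambda\log n}\le2k\log n$, and $m\le2^\lambda\le n^{2k}$. The factors polynomial in $m$ are thus absorbed in $n^{O(k)}$. The space bound follows from the depth of the recursion.
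\end{proof}

The hypothesis of Lemma~\ref{lem:correct} is void for the initial call. So either this call returns and $P$ is complete, or a deficient face is reported and Lemma~\ref{lem:extract} produces a new vertex. With Lemma~\ref{lem:time}, this proves:

\begin{theorem}\label{thm:main}
Let $P\subset\Rd$ be a polytope given by $n$ inequalities of total bit length $L$, and let $V$ be a set of $m$ vertices of $P$. A deterministic algorithm either finds a vertex of $P$ outside $V$ or correctly asserts that there is none, in time $n^{O(\sqrt{d\log m})}L^{O(1)}$ and space polynomial in $L$ and $m$.
\end{theorem}

Now let an arbitrary system of inequalities and an arbitrary nonempty finite set $X$ be given. We check in polynomial time that all points of $X$ satisfy the system and that its solution set $P$ is bounded. If either check fails, $P\neq\conv X$. Otherwise let $V$ consist of the points of $X$ at which the tight inequalities have rank $d$. Then $P=\conv X$ if and only if $V$ is the whole vertex set of $P$. This gives:

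\begin{theorem}\label{thm:verify}
Whether $n$ inequalities and $m$ points in $\Rd$ describe the same polytope can be decided deterministically in time $n^{O(\sqrt{d\log m})}L^{O(1)}$.
\end{theorem}

\section{Vertex enumeration and convex hulls}
\label{sec:hull}

Let $P$ be a nonempty polytope given by $n$ inequalities. We start with $V=\emptyset$, apply Theorem~\ref{thm:main}, and add the vertex that it finds to $V$. We repeat this until the algorithm asserts that no vertex is missing. The first $j$ vertices take $j$ rounds, each with $|V|<j$. One more round confirms that the list is complete. As in the proof of Lemma~\ref{lem:time}, the factor $j$ is absorbed in $n^{O(\sqrt{d\log j})}$. We obtain:

\begin{theorem}\label{thm:vertices}
The $m$ vertices of a polytope in $\Rd$ given by $n$ inequalities can be listed deterministically in time $n^{O(\sqrt{d\log m})}L^{O(1)}$ and space polynomial in $L$ and $m$. For every $j\le m$, the first $j$ vertices are output within time $n^{O(\sqrt{d\log j})}L^{O(1)}$.
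\end{theorem}

Next, let points $p_1,\dots,p_n$ be given, not all equal. After passing to their affine hull and translating their centroid to the origin, we may assume that the origin is interior to their convex hull. This increases the bit length only polynomially. The polar
$$\{\,y\mid p_i\cdot y\le1\text{ for all } i\in[n]\,\}$$
is then a polytope given by $n$ inequalities. Its vertices $y$ correspond bijectively to the facet inequalities $y\cdot x\le1$ of the hull. Theorem~\ref{thm:vertices} therefore yields:

\begin{theorem}\label{thm:hull}
The $m$ facets of the convex hull of $n$ points in $\Rd$ can be listed deterministically in time $n^{O(\sqrt{d\log m})}L^{O(1)}$ and space polynomial in $L$ and $m$. For every $j\le m$, the first $j$ facets are output within time $n^{O(\sqrt{d\log j})}L^{O(1)}$.
\end{theorem}

\paragraph{Remark.}
Theorem~\ref{thm:vertices} extends to a nonempty pointed polyhedron $\{x\mid Ax\le b\}$ if $m$ counts both vertices and extreme rays. These are in bijection with the vertices of the $d$-dimensional or lower-dimensional polytope
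$$\Bigl\{\,(x,t)\Bigm| Ax\le tb,\ \ t\ge0,\ \ t+\sum_{i=1}^n(tb_i-a_i\cdot x)=1\,\Bigr\}.$$
The hardness result of~\cite{KBBEG08} concerns the different task of listing the vertices alone.

\section{Polytopes given implicitly}
\label{sec:oracle}

Let $R\subset\Rd$ be a polytope given by an oracle that maximizes rational linear functions over $R$. In this section, $L\ge d$ is a given bound on the bit length of each vertex of $R$, and $N$ is the total number of vertices and facets of $R$. We use the following consequences of the equivalence of optimization and separation.

\begin{lemma}[Gr\"otschel, Lov\'asz and Schrijver {\cite[Chapter~6]{GLS88}}]\label{lem:gls}
The affine hull of $R$ can be computed with time and number of oracle calls polynomial in $L$. If $R$ is full-dimensional, then for a rational point $x$ one can either establish that $x\in R$ or find a facet inequality of $R$ that $x$ violates, with time and number of oracle calls polynomial in $L$ and the bit length of $x$.
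\end{lemma}

By the first statement, we may assume that $R$ is full-dimensional and $d\ge1$. We maintain a polytope $P\supseteq R$, given by inequalities, and a set $V\subseteq R$ of vertices of $P$. Initially $V=\emptyset$, and $P$ is the cube $[-2^{L+1},2^{L+1}]^d$, which contains $R$ in its interior.

In each round we apply Theorem~\ref{thm:main} to $P$ and $V$. If it produces a vertex $x$ of $P$ outside $V$, we apply Lemma~\ref{lem:gls} to $x$. If $x\in R$, we add $x$ to $V$. Otherwise we add the violated facet inequality, scaled to coprime integer coefficients, to the description of $P$. We stop when Theorem~\ref{thm:main} asserts that no vertex is missing.

\begin{lemma}\label{lem:rounds}
The process stops after at most $N+1$ rounds. At that time, $V$ is the vertex set of $R$, and the added inequalities are exactly the facet inequalities of $R$.
\end{lemma}
\begin{proof}
A vertex of $P$ that lies in $R$ is a vertex of every polytope between $R$ and $P$. So the points of $V$ are vertices of $R$, and they remain vertices of $P$ when $P$ shrinks. An added inequality is violated by a point of the current $P$, so it has not been added before. Hence every round but the last finds a new vertex or a new facet of $R$.

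In the last round $P=\conv V\subseteq R\subseteq P$. Thus $V$ is the vertex set of $R$, and every facet of $R$ is defined by one of the inequalities of $P$. It is not defined by an inequality of the cube, because $R$ lies in the interior of the cube.
\end{proof}

At all times $|V|\le N$, and $P$ has at most $N+2d\le2N$ inequalities, each of bit length $L^{O(1)}$. Theorem~\ref{thm:main} bounds the cost of a round, and we conclude:

\begin{theorem}\label{thm:oracle}
Let $R\subset\Rd$ be a polytope with $N$ vertices and facets in total, given by a linear optimization oracle and a bound $L\geq d$ on the bit length of each vertex. All vertices and facets of $R$ can be listed deterministically with $N^{O(\sqrt{d\log N})}L^{O(1)}$ time and oracle calls.
\end{theorem}

\paragraph{Remark.}
Linear programming provides the oracle for projections, Minkowski sums, intersections, and convex hulls of unions of polytopes, each given by inequalities or by points. For a projection, $d$ is the dimension of the image. The bound counts vertices and facets together. For hardness results on these operations when only one of the two lists is counted, see Tiwary~\cite{Tiw08}.

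\end{document}
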